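# A Higman embedding theorem for periodic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every recursively presented periodic group embeds in a finitely presented periodic group. In particular, a single finitely presented periodic group contains all the free Burnside groups $B(m,n)$.

## 1. Introduction

Novikov's problem asks for an infinite finitely presented periodic group. The closest earlier results are the following.

* Ivanov [10] embedded $B(2,n)$, for odd $n>2^{16}$, in a *weakly* finitely presented periodic group. His presentation has infinitely many generators and relations. For odd $n>10^{78}$ he later obtained such a group of exponent $n$ [11].
* Ol'shanskii and Sapir [12] embedded $B(2,n)$, for large odd $n$, in a finitely presented extension of a group of exponent $n$ by $\mathbb Z$. See also [11]. These groups are not periodic.
* A solution of Novikov's problem was announced by OpenAI in 2026 [13]. As I recall it, the example is a Steinberg group over an algebra of characteristic 2 defined by a self-simulating computation. I have not been able to consult that manuscript, and none of its results is used here.

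We determine all finitely generated subgroups of finitely presented periodic groups. Call a countable group *recursively presented* if it has a generating sequence for which the set of words equal to $1$ is recursively enumerable (r.e.).

**Theorem.** *Every recursively presented periodic group embeds in a finitely presented periodic group.*

**Corollary.**

1. *A finitely generated group embeds in a finitely presented periodic group if and only if it is periodic and recursively presented.*
2. *Some finitely presented periodic group contains every finite group and every $B(m,n)$, $m,n\ge1$.*
3. *Some finitely presented periodic group has unsolvable word problem.*

Part 2 strengthens Theorem A of [10] by removing the word "weakly" and all conditions on the exponent. To my knowledge, the Theorem and all three consequences are new, and no finitely presented periodic group was known to contain an infinite free Burnside group. Our groups have unbounded exponent, so we do not settle the bounded-exponent form of Novikov's problem.

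**Method.** We construct finitely presented groups $G_i$ with $G_i\cong G_{i+1}\wr T_i$, where $T_i$ is finite of exponent 60. The presentation of $G_i$ contains a circuit that recognizes the relations of $G_{i+1}$. An error-correcting code forces the words of length at most $2^{i^2}$ in $G_i$ to have finite order, and periodicity follows.

The self-reference follows Gács [7] and Durand, Romashchenko and Shen [6]. I owe to [13] the idea that it is relevant to Novikov's problem. Short presentations of direct powers of superperfect groups were found by Bridson [4]. Proving periodicity through wreath recursions follows Grigorchuk [8], and the Künneth argument in Lemma 1 follows [3]. The statement is modelled on Higman's theorem [9].

## 2. Conventions

Wreath products are restricted. We write $g@z$ for the base element with value $g$ at $z$ and $1$ elsewhere, so that $t(g@z)t^{-1}=g@tz$. The finitary alternating group $A$ acts on $\mathbb N$. Finite top groups act regularly unless stated otherwise.

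Homology is integral, and *superperfect* means $H_1=H_2=0$. We use four standard facts.

* **(F1)** If $F$ is perfect and $R\lhd F$, then $[[R,F],F]=[R,F]$, and $F/Z(F)$ has trivial centre. Perfect subgroups that commute modulo the centre commute. All of this follows from the three subgroups lemma.
* **(F2)** The kernel of a central extension $\tilde E\to E$ with $\tilde E$ perfect is isomorphic to the cokernel of $H_2(\tilde E)\to H_2(E)$.
* **(F3)** A homomorphism from a superperfect group lifts uniquely through any central extension.
* **(F4)** If $E$ is perfect, then $H_2(E\wr A)=H_2(E)\oplus H_2(A)$, by the Lyndon–Hochschild–Serre spectral sequence. Also $H_2(A)=\mathbb Z/2$.

Fix $S=\mathrm{SL}_2(\mathbb F_5)$. It is superperfect, has order 120 and exponent 60, and maps onto $\mathrm{Alt}(5)$.

A **letter** of a group $G$ is a homomorphism $S\to G$. We say that letters commute, or generate a subgroup, if their images do. Conjugates of letters, and products of commuting letters, are defined pointwise.

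For a set $X$, let $F(X)$ be the free product of copies of $S$ indexed by $X$. It is perfect, and each $x\in X$ is a letter of it. The length $|f|$ of $f\in F(X)$ is the least number of factors $x(s)$ with product $f$. Put $F_c=F(\{1,\dots,c\})$.

## 3. Preparing the given group

### 3.1. Killing homology

**Lemma 1.** *Every recursively presented periodic group $H$ embeds in a superperfect recursively presented periodic group.*

*Proof.* The group $\Lambda=B(2,665)$ has solvable word problem [1] and is nonamenable [2]. By nonamenability [5, §4.9], there are a finite set $K\subset\Lambda$ and a map $\omega:\Lambda\to K$ such that every point has exactly two preimages under $x\mapsto x\omega(x)$.

Let $\Omega\subset K^\Lambda$ be the set of all such $\omega$. It is nonempty, compact and invariant under the left shift, and it is defined by a computable list of forbidden finite patterns. The sets $U_a=\{\omega\in\Omega:\omega(1)=a\}$, $a\in K$, partition $\Omega$. Their translates $a^{-1}U_a=\{\omega:\omega(a^{-1})=a\}$ cover it exactly twice.

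Put $H^+=C(\Omega,H)\rtimes\Lambda$, where $C$ denotes locally constant functions. This group is periodic and contains $H$ as the constant functions. For clopen $U$, let $h^U$ be the function equal to $h$ on $U$ and to $1$ elsewhere.

The group $H^+$ is generated by $\Lambda$ and the $h^U$ with $U$ a cylinder. A word with trivial image in $\Lambda$ effectively determines a finite partition of $K^\Lambda$ into cylinders, with a word of $H$ on each cylinder. It is trivial exactly when each cylinder either misses $\Omega$ or carries a trivial word. By compactness, this condition is r.e. So $H^+$ is recursively presented, uniformly in $H$.

For $\xi\in H_q(H)$, let $\mu(U)\in H_q(H^+)$ be its image under $h\mapsto h^U$. The function $\mu$ is $\Lambda$-invariant. If it is finitely additive, then
$$\mu(\Omega)=\sum_a\mu(U_a)=\sum_a\mu(a^{-1}U_a)=2\mu(\Omega),$$
so $\xi$ dies in $H^+$.

Additivity is clear for $q=1$. For $q=2$ it holds if $\xi$ comes from a subgroup $L\le H$ for which $H_1(L)\to H_1(H)$ is zero. Indeed, $h\mapsto h^{U\sqcup V}$ factors through the diagonal $H\to H\times H$. The Künneth component of the image of $\xi$ in $H_1(H)\otimes H_1(H)$ then vanishes by naturality.

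Thus, in the chain $H\le H^+\le H^{++}\le\cdots$, one step kills $H_1$ and two steps kill $H_2$. The union is the required group. ∎

From now on, $H$ is recursively presented, periodic and superperfect.

### 3.2. Generators with finite local subgroups

Put $E_0=H\wr A$ and $E_{c+1}=E_c\wr A$. These groups are perfect, periodic and recursively presented. By (F4), each $H_2(E_c)$ is finite.

**Lemma 2.** *For each $c\ge0$ there are an integer $M\ge120$ and a computable sequence of letters $x_1,x_2,\dots$ generating $E_c$ such that:*

*(a) $E_c$ is defined by the relations that hold within small families, where a family is small if it has at most six members and generates a subgroup of order at most $M$;*

*(b) any $c$ of the letters generate a subgroup of order at most $M$.*

*Proof.* Call the conjugates in $A$ of a fixed surjection $S\to\mathrm{Alt}(5)\le A$ the *standard letters*. The group $A$ is defined by relations involving at most six standard letters each. To see this, use Carmichael's presentation
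$$A=\langle y_p\ (p\ge3)\mid y_p^3=1,\ (y_py_q)^2=1\ (p\ne q)\rangle,\qquad y_p=(1\,2\,p).$$
Each $y_p$ is a value of a chosen standard letter. All values of any one standard letter are words in at most five of the $y_p$.

*The case $c=0$.* Enumerate all conjugates in $E_0$ of standard letters. They generate $E_0$, since $H$ is perfect. The *support* of such a letter is the five-point support of its image in $A$.

Call a family *flat* if it is simultaneously conjugate to a family of standard letters. Let $\hat E$ be the group defined by all relations within flat families of at most six members. Such a family generates a group of order at most $30!$, so it suffices to prove $\hat E=E_0$.

Two letters whose supports share at most one point form a flat family. Indeed, each letter has the form $f\sigma f^{-1}$, with $\sigma$ standard and $f$ in the base group. Only the restriction of $f$ to the support of $\sigma$ matters, and this restriction may be multiplied on the right by a constant. So one $f$ can be chosen for both letters.

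Now let $x,y$ be any two of our letters and let $a=x(s)$. Write $y=f\sigma f^{-1}$ and choose four points outside both supports. For each $p$ in the support of $y$, choose a standard letter $\sigma_p$ supported on $p$ and these four points. Put $y^{(p)}=f\sigma_pf^{-1}$.

The letter $y$ and the five $y^{(p)}$ form a flat family, and the values of $y$ are words in the $y^{(p)}$. The same words work in the conjugate of this family by $a$. Each triple $x,\ y^{(p)},\ ay^{(p)}a^{-1}$ is also flat. Hence, in $\hat E$, conjugation by $x(s)$ takes the generator $y$ to the generator named $aya^{-1}$.

It follows that the kernel of $\hat E\to E_0$ is central. The inclusion $A\to E_0$ lifts to $\hat E$, and it is onto on $H_2$ by (F4). By (F2), the kernel is trivial.

*From $c$ to $c+1$.* The index sets of small families form an r.e. collection. Enumerate them as $J_1,J_2,\dots$, listing each at least twice. Generate $E_c\wr A$ by the standard letters of the new top group and by the letters $x_n@p$ with $n\in J_p$. Impose:

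* the above relations of $A$;
* for each $p$, the relations among the $x_n@p$, $n\in J_p$;
* $a(x_n@p)a^{-1}=x_n@ap$, whenever $a$ is a value of a standard letter and $n\in J_p\cap J_{ap}$;
* commutation of $x_n@p$ with $x_{n'}@p'$, for $p\ne p'$.

Point stabilizers in $A$ are generated by standard letters, and any point can be sent to any other by a value of a standard letter. So these relations imply that $a(x_n@p)a^{-1}$, for arbitrary $a\in A$, depends only on $n$ and $ap$. This defines $x_n@q$ for all $q$.

By transitivity, the relations of $E_c$ hold at each $q$. By double transitivity, letters at distinct points commute. We have therefore presented $E_c\wr A$. Each relation involves at most six letters, which generate a group of bounded order. This proves (a), with a larger $M$.

Take $c+1$ of the new letters. If none is standard, they generate a group of order at most $M^{c+1}$. Otherwise at most $c$ of them have the form $x_n@p$. They then lie in a permutational wreath product $\Delta\wr\mathrm{Sym}(5c+5)$ with $|\Delta|\le M$. This proves (b). ∎

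Apply Lemma 2 with $c=7$, and fix the resulting $M$. Rename the letters $\eta_1,\eta_2,\dots$, and put
$$F=F(\{\eta_1,\eta_2,\dots\}),\qquad \mathcal K=\ker(F\to E_7),\qquad D=F/[\mathcal K,F].$$
By (F2), $D$ is a central extension of $E_7$ with finite kernel, so it is periodic. By (F3), it contains $H$. **It remains to embed $D$ in a finitely presented periodic group.**

### 3.3. A finite list of relation types

A **type** of arity $c$ is a finitely normally generated subgroup $R\lhd F_c$ with $R=[R,F_c]$. A tuple $x\in X^c$, with repetitions allowed, defines a homomorphism $F_c\to F(X)$. The **relation** $R(x)$ declares the image of $R$ to be trivial.

We fix a finite list $\mathcal T$ of types, all of arity at most 7. It has three parts.

**Basic types.** These express the following conditions on letters:

* $x=1$;
* $x=y$;
* $x$ and $y$ commute;
* $y$ and $y'$ commute and $x=yy'$;
* $t(s)\,x\,t(s)^{-1}=y$, with one type for each $s\in S$.

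The quotients $F_c/R$ are $1$, $S$, $S\times S$, $S\times S$ and $S*S$. All have $H_2=0$, so $R=[R,F_c]$ by (F2).

**Special types.** If $K\lhd F_c$ has finite index, then $[K,F_c]$ has finite index by (F2). It is therefore a type, by (F1). The special types are the $[K,F_7]$ with $|F_7:K|\le M$.

A *special relation* is a relation $[K,F_7](x)$, where $x$ is a tuple of $\eta$'s and the image of $K$ under $x$ is trivial in $E_7$. The set of special relations is r.e., and we fix an enumeration of it.

*The special relations define $D$.* They clearly hold in $D$. Conversely, by Lemma 2(a), $[\mathcal K,F]$ is normally generated by commutators $[r,\eta_n(s)]$ in which $r\in\mathcal K$ involves at most six letters. By Lemma 2(b), each such commutator is killed by a special relation.

**Laws.** Put $\Gamma_0=1$. For $c=1,\dots,7$ define successively
$$M_c=\max\bigl(M,\ |\Gamma_{c-1}\wr S^c|\bigr),\qquad L_c=[V_c,F_c],\qquad \Gamma_c=F_c/L_c.$$
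Here $V_c$ is the intersection of the kernels of all homomorphisms from $F_c$ to groups of order at most $M_c$.

Each $L_c$ is a fully invariant type, and each $\Gamma_c$ is finite. By Lemma 2(b), *$L_c$ holds in $D$ on every $c$-tuple of $\eta$'s.*

## 4. The presentations

For large $i$ we define a finite list $P_i$ of relations $R(x)$, with $R\in\mathcal T$, on the set
$$X_i=\{0,1\}^{i^4}.$$
Let $G_i$ be the resulting quotient of $F(X_i)$. It is finitely presented.

For $n\le i$, let $\eta_n^i\in X_i$ be the binary expansion of $n$, padded with leading zeros.

### 4.1. The code

Put
$$d=d_i=2^{i^2},\qquad m=m_i=7(d+1)(i+1)^4,\qquad T=T_i=S^m.$$
Divide the coordinates into seven equal blocks, and write $z^{(j)}$ for block $j$ of $z\in T$.

Fix distinct elements $s_0,s_1\in S\setminus\{1\}$. The **codeword** $\hat u$ of $u\in X_{i+1}$ is obtained by replacing each bit $\epsilon$ by $d+1$ copies of $s_\epsilon$. A codeword fills one block. Distinct codewords differ in more than $d$ coordinates.

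For $n\le i$, let $p_n\in T$ have the codeword of $\eta_n^{i+1}$ in its first block and $1$ elsewhere. For $0\le a\le m$, let $p_{n,a}$ agree with $p_n$ in the first $a$ coordinates and equal $1$ in the others. Thus $p_{n,0}=1$ and $p_{n,m}=p_n$.

### 4.2. The circuit

We use a Boolean circuit $\mathcal C_i$ with input nodes $(a,s)$, for $1\le a\le m$ and $s\in S$. Its other nodes are constants, NOT nodes and binary AND nodes. A point $z\in T$ determines a truth assignment $\alpha_z$ on all nodes, in which $(a,s)$ is true exactly when $z_a=s$.

The circuit must have output nodes that are true exactly under the following conditions:

* $w_j$, for $j\le7$: the block $z^{(j)}$ is a codeword;
* $w_=$: all seven blocks of $z$ are equal;
* $h_n$, for $n\le i$: $z=p_n$;
* $w_R$, for $R\in\mathcal T$ of arity $c$: the first $c$ blocks are codewords $\hat u_1,\dots,\hat u_c$, and $R(u_1,\dots,u_c)$ is in the list $P_{i+1}$.

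Lemma 3 below provides such circuits.

A **pattern** $C$ is a truth assignment on at most 120 nodes. Put $[C]=\{z:\alpha_z\supset C\}$. For a node $v$, we write $v$ and $\neg v$ for the two patterns with domain $\{v\}$. Two patterns *conflict* if they disagree at some node.

A pattern is *forbidden* in either of two cases:

* its domain consists of the 120 input nodes of one coordinate, and it does not make exactly one of them true;
* its domain consists of a non-input node and its predecessors, and it violates the rule of that node.

The full assignments with no forbidden restriction are exactly the $\alpha_z$.

### 4.3. Generators and relations

The generators are:

* *top letters* $\tau_a$, for $1\le a\le m$;
* letters $\Phi_{j,C}$, for $1\le j\le7$ and all patterns $C$;
* letters $\eta_{n,a}$, for $n\le i$ and $0\le a\le m$, where $\eta_{n,0}=\eta_n^i$.

Generators other than the $\eta_n^i$ are named by distinct strings in $X_i$ beginning with 1. Unused strings are called *idle*.

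The list $P_i$ consists of the following relations.

* **(P1)** Distinct top letters commute. Idle letters are trivial.
* **(P2)** If $C$ has fewer than 120 nodes and $v$ is not among them, then $\Phi_{j,C\cup v}$ and $\Phi_{j,C\cup\neg v}$ commute, and their product is $\Phi_{j,C}$.
* **(P3)** If $C$ and $C'$ conflict, then $\Phi_{j,C}$ and $\Phi_{j',C'}$ commute, for all $j,j'$.
* **(P4)** $\Phi_{j,C}=1$ for forbidden $C$, and $\Phi_{j,\neg w_j}=1$.
* **(P5)** If coordinate $a$ is outside block $j$, then for all $s\in S$ and all input nodes $(b,r)$,
$$\tau_a(s)\,\Phi_{j,(b,r)}\,\tau_a(s)^{-1}=\Phi_{j,(b,r')},$$
where $r'=sr$ if $b=a$ and $r'=r$ otherwise.
* **(P6)** $\Phi_{j,w_=}=\Phi_{1,w_=}$.
* **(P7)** $R(\Phi_{1,w_R},\dots,\Phi_{c,w_R})$, for each $R\in\mathcal T$ of arity $c$.
* **(P8)** $\eta_{n,m}=\Phi_{1,h_n}$. Also $\eta_{n,a}=\tau_a(s)\eta_{n,a-1}\tau_a(s)^{-1}$ for $a\ge1$, where $s$ is coordinate $a$ of $p_n$.
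* **(P9)** $L_c(x)$, for all $c\le7$ and all $x\in X_i^c$.
* **(P10)** The special relations that appear within the first $i$ computation steps of the enumeration and involve only $\eta_1,\dots,\eta_i$, written in the letters $\eta_n^i$.

Every relation in this list has a type in $\mathcal T$.

**Lemma 3.** *There is an $i_0$ such that circuits and names with the stated properties can be chosen simultaneously for all $i\ge i_0$.*

*Proof.* Fix a one-tape Turing machine $U$ whose input consists of a program $e$, an integer $i$ in unary, and the input bits of a point $z\in T_i$. It computes the outputs of §4.2 and writes them in its first tape cells, with one change. To test whether $R(u)$ is in $P_{i+1}$, it runs $e$ on the input $(e,i+1,R,u)$. The running time of $U$ is polynomial in $m_i$, $|e|$ and the running times of these calls.

Let $\mathcal C(e,i)$ be the usual tableau circuit for the first $2^{i^3}$ steps of $U$, with $e$ and $i$ supplied by constant nodes. It is a square array of copies of one fixed circuit. For $i\ge|e|$, each node has an address of $O(i^3)$ bits. Its kind and its predecessors can be computed from this address in time polynomial in $i$. The addresses of the input and output nodes can also be computed in such time. All constants are independent of $e$.

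Hence there is an $i_1$ such that, for $i\ge\max(i_1,|e|)$, we can name each generator by writing its kind and indices in $i^4$ bits. Let $P(e,i)$ be the list (P1)–(P10) formed from $\mathcal C(e,i)$.

One algorithm, given $(e,i,R,x)$ with $i$ in this range, decides in time polynomial in $i$ whether $R(x)$ is listed in $P(e,i)$. Indeed, (P1)–(P9) are explicit conditions on boundedly many addresses and indices, and (P10) requires $i$ steps of a fixed enumeration. This algorithm inspects only the wiring of the circuit. It never runs $e$.

Now take $e$ to be a program for this algorithm. On input $(e,i,z)$, the machine $U$ then halts in $2^{O(i^2)}$ steps, which is less than $2^{i^3}$ for large $i$. For such $i$, the outputs of $\mathcal C(e,i)$ are correct with respect to $P(e,i+1)$. Put $\mathcal C_i=\mathcal C(e,i)$ and $P_i=P(e,i)$. ∎

From now on $i\ge i_0\ge2$.

## 5. The wreath recursion

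### 5.1. Labels

Call the members of $X_i$ other than top letters *data letters*. Each data letter has **labels** in $X_{i+1}$ at certain points of $T$:

* $\Phi_{j,C}$ has label $u$ at $z$ if $z\in[C]$ and $z^{(j)}=\hat u$;
* $\eta_{n,a}$ has label $\eta_n^{i+1}$ at $p_{n,a}$.

There are no other labels. Define
$$\theta:F(X_i)\longrightarrow F(X_{i+1})\wr T$$
as follows. The letter $\tau_a$ goes to factor $a$ of $T=S^m$. A data letter goes to the product of the $u@z$ over the points $z$ at which it has a label $u$.

For a set $I$ of coordinates, let $T_I\le T$ be the subgroup supported on $I$. A **cube** is a coset $T_Iz$ with $|I|\le d$.

**Lemma 4.** *On any cube, each data letter has at most one distinct label. The set of all labels of all data letters on a cube either has at most seven elements or is contained in $\{\eta_1^{i+1},\dots,\eta_i^{i+1}\}$. The second alternative holds if the cube contains $1$.*

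*Proof.* Two points of a cube differ in at most $d$ coordinates. So, on a cube, each block takes at most one codeword value. This proves the first assertion. It also gives the bound seven when the cube contains no point $p_{n,a}$.

Suppose the cube contains some $p_{n,a}$, as it does if it contains $1=p_{1,0}$. Blocks $2,\dots,7$ of $p_{n,a}$ consist of 1's, so they are at distance greater than $d$ from every codeword. Each entry of its first block is either $1$ or the corresponding entry of $p_n$. That block is therefore at distance greater than $d$ from every codeword except that of $\eta_n^{i+1}$. So only the stated labels occur. ∎

We record a consequence of the multiplication rule in a wreath product.

**(∗)** *Let $f\in F(X_i)$, let $I$ be the set of coordinates of its top letters, and write $\theta(f)=\varphi t$ with $\varphi$ in the base group. Then $t\in T_I$. Each $\varphi(z)$ has length at most $|f|$ and involves only labels occurring on $T_Iz$.*

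For $Y\subset X_i$, let $N_i(Y)$ be the normal closure in $F(Y)$ of the relations of $P_i$ whose tuples lie in $Y$.

**Lemma 5.** *Let $|Y|\le7$, let $I$ be the set of coordinates of the top letters in $Y$, and let $Q$ be a coset of $T_I$. Let $Y_Q$ be the set of labels on $Q$ of the data letters in $Y$, so that $|Y_Q|\le7$. If $r\in N_i(Y)$, then $\theta(r)$ lies in the base group, and*
$$\theta(r)(z)\in N_{i+1}(Y_Q)\qquad\text{for all }z\in Q.$$

*Proof.* Restricting $\theta$ to $Q$ gives a homomorphism $F(Y)\to F(Y_Q)^Q\rtimes T_I$. The subgroup $N_{i+1}(Y_Q)^Q$ is normal in the target. It therefore suffices to check the defining relations.

By the definition of labels, $\theta$ kills (P1)–(P6) and (P8).

A relator from (P7) has trivial components outside $[w_R]$. At a point of $[w_R]$, its component belongs to the relation $R(u_1,\dots,u_c)$ of $P_{i+1}$, where the $u_j$ are the labels at that point.

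A relator from (P10) has trivial components except at $1$. There it gives the same special relation in the $\eta_n^{i+1}$, which is listed in $P_{i+1}$.

It remains to check a law $L_c(x)$. Suppose first that all entries of $x$ are data letters. The component at $z$ is obtained by killing the entries that have no label at $z$ and substituting labels for the others. Since $L_c$ is fully invariant, the result is trivial or lies in $L_c(u)$ for some tuple $u$ from $Y_Q$.

Now suppose that $x$ contains a top letter. Let $I'\subset I$ be the set of coordinates of its top letters, and let $Q'\subset Q$ be a coset of $T_{I'}$. There are at most $c-1$ data entries, and each has at most one distinct label on $Q'$.

Give each data entry its own free factor of $F_{c-1}$, and use that factor in place of its label. This defines a homomorphism
$$F_c\longrightarrow F_{c-1}^{\,Q'}\rtimes T_{I'},$$
from which the restriction of $\theta$ to $Q'$ is recovered by substituting labels for these factors.

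The quotient $\Gamma_{c-1}^{\,Q'}\rtimes T_{I'}$ has order at most $M_c$. So the image of $V_c$ in this quotient is trivial, and hence so is the image of $L_c$. Thus $L_c$ maps into $L_{c-1}^{\,Q'}$, where $L_0=1$. After substitution, its components are trivial or belong to laws on tuples from $Y_Q$. ∎

### 5.2. The isomorphism

**Proposition 6.** *The map $\theta$ induces an isomorphism $G_i\to G_{i+1}\wr T_i$.*

*Proof.* It induces a homomorphism by Lemma 5. We construct an inverse, working in $G_i$. By (P1), the top letters define a homomorphism $T\to G_i$, and we use the same notation for elements of $T$ and their images.

*Step 1: each node gives a central decomposition.* Let $W$ be the perfect subgroup generated by all the $\Phi_{j,C}$. We first show that patterns with at most one node suffice to generate it.

Suppose $C$ has two distinct nodes $v,v'$. Let $C_v$ be $C$ with $v$ deleted, and let $C^v$ be $C$ with its value at $v$ reversed. By (P2),
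$$\Phi_{j,C_v}=\Phi_{j,C}\Phi_{j,C^v},\qquad \Phi_{j,C_{v'}}=\Phi_{j,C}\Phi_{j,C^{v'}}.$$
The patterns $C,C^v,C^{v'}$ conflict pairwise. So (P3) gives
$$[\Phi_{j,C_v}(s),\Phi_{j,C_{v'}}(s')]=\Phi_{j,C}([s,s']).$$
Since $S$ is perfect, the claim follows by induction on the size of $C$.

For a node $v$ and $\epsilon\in\{0,1\}$, let $W_v^\epsilon$ be the subgroup generated by all $\Phi_{j,C}$ with $C(v)=\epsilon$. The subgroups $W_v^0$ and $W_v^1$ commute by (P3). They generate $W$ by the claim and (P2). The group $\bar W=W/Z(W)$ has trivial centre, so
$$\bar W=\bar W_v^0\times\bar W_v^1.$$

*Step 2: common refinement.* If $N$ is a perfect normal subgroup of $\bar W$, then
$$N=[N,\bar W]=(N\cap\bar W_v^0)\times(N\cap\bar W_v^1).$$
Both factors are again perfect and normal. Treating the nodes in turn, we obtain a direct decomposition
$$\bar W=\prod_\alpha\bar W_\alpha,\qquad \bar W_\alpha=\bigcap_v\bar W_v^{\alpha(v)},$$
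over all full truth assignments $\alpha$.

Let $\pi_\alpha:W\to\bar W_\alpha$ be the projection. It kills $\Phi_{j,C}$ if $C\not\subset\alpha$. By (P2), it follows that $\pi_\alpha\Phi_{j,C}=\pi_\alpha\Phi_{j,\emptyset}$ if $C\subset\alpha$. By (P4), $\bar W_\alpha$ is therefore trivial unless $\alpha=\alpha_z$ for some $z\in T$. Write $\pi_z$ for $\pi_{\alpha_z}$.

Let $\psi_{j,z}:S\to W$ be the unique lift of $\pi_z\Phi_{j,\emptyset}$, given by (F3). By (F1),
$$\psi_{j,z}\text{ and }\psi_{j',z'}\text{ commute whenever }z\ne z'.\tag{1}$$
Uniqueness of lifts now gives
$$\Phi_{j,C}=\prod_{z\in[C]}\psi_{j,z}.\tag{2}$$
By (P4), $\psi_{j,z}$ is trivial unless $z^{(j)}$ is a codeword. By (P6), $\psi_{j,z}=\psi_{1,z}$ if all blocks of $z$ are equal.

*Step 3: translation.* By (1), the $\psi_{j,z}$ for fixed $j$ define a homomorphism $\Psi_j:S^T\to W$.

The group $S^T$ is generated by the functions that are constant on a set $\{z:z_b=r\}$ and trivial elsewhere. Indeed, $S$ is perfect, so commutators of such functions generate the functions that are constant on an intersection of these sets and trivial elsewhere. These intersections include all singletons.

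By (2) and (P5), $\Psi_j$ is equivariant on these generators under each $\tau_a(s)$ with $a$ outside block $j$. Hence
$$t\psi_{j,z}t^{-1}=\psi_{j,tz}\qquad\text{whenever }t^{(j)}=1.\tag{3}$$

For $u\in X_{i+1}$, choose $j$ and $z$ with $z^{(j)}=\hat u$, and put
$$u^*=z^{-1}\psi_{j,z}z.$$
For fixed $j$, this is independent of $z$ by (3). Taking $z=(\hat u,\dots,\hat u)$ shows that it is independent of $j$.

*Step 4: the relations of the wreath product.* Let $R(u_1,\dots,u_c)$ be listed in $P_{i+1}$. Choose $z$ whose first $c$ blocks are $\hat u_1,\dots,\hat u_c$, so that $z\in[w_R]$.

Applying $\pi_z$ to (P7) shows that the homomorphism $F_c\to W$ given by $\psi_{1,z},\dots,\psi_{c,z}$ sends $R$ into $Z(W)$. Since $R=[R,F_c]$, it kills $R$. Conjugating by $z^{-1}$ gives $R(u_1^*,\dots,u_c^*)$. So $u\mapsto u^*$ defines a homomorphism $G_{i+1}\to G_i$.

Next let $u,v\in X_{i+1}$ and $1\ne t\in T$. Since the first two blocks can be chosen independently, there is a $z$ with $z^{(1)}=\hat u$ and $(zt)^{(2)}=\hat v$. Conjugation by $z$ takes $u^*$ and $tv^*t^{-1}$ to $\psi_{1,z}$ and $\psi_{2,zt}$. These commute by (1).

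We obtain a homomorphism $\iota:G_{i+1}\wr T\to G_i$ extending $T\to G_i$, with $\iota(u@z)=zu^*z^{-1}$.

*Step 5: the maps are inverse.* The composite $\iota\theta$ fixes the top letters. It fixes the $\Phi_{j,C}$ by (2). By (P1) and (P8), these letters generate $G_i$, so $\iota\theta$ is the identity.

Conversely, $\theta\Psi_j$ sends $s@z$ to $u(s)@z$ if $z^{(j)}=\hat u$, and to $1$ if $z^{(j)}$ is not a codeword. This holds because the homomorphism so described agrees with $\theta\Psi_j$ on the generators of $S^T$ from Step 3. Hence $\theta(u^*)=u@1$, and $\theta\iota$ is the identity. ∎

## 6. Proof of the Theorem

Put $G=G_{i_0}$. Identify $G_{i+1}$ with the subgroup $G_{i+1}@1$ of $G_i$. This identifies $\eta_n^{i+1}$ with $\eta_n^i$ for $n\le i$, so each $\eta_n$ determines a letter of $G$.

Every special relation is listed in $P_i$ for all large $i$. We therefore have a homomorphism
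$$\rho:D\to G,\qquad \eta_n\mapsto\eta_n^i\quad(i\ge\max(n,i_0)).$$

### $G$ is periodic

First let $f\in F(X_i)$ satisfy $|f|\le d_i$. Then $\theta(f^{60})$ lies in the base group. By (∗), each of its components involves only labels from one cube.

By Lemma 4, there are two cases. If these labels number at most seven, they generate a finite subgroup of $G_{i+1}$, by (P9). Otherwise they generate a subgroup of the periodic group $\rho(D)$. Thus each of the finitely many components has finite order. By Proposition 6, $f$ has finite order in $G_i$.

Now let $f\in F(X_{i_0})$ be arbitrary. Iterating (∗) and Proposition 6, we see that $f^{60^k}$ lies in a subgroup of $G$ that is a finite direct power of $G_{i_0+k}$. Its components are represented by words of length at most $60^k|f|$. For large $k$,
$$60^k|f|\le2^{(i_0+k)^2}=d_{i_0+k}.$$
All the components then have finite order, and so does $f$.

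### $\rho$ is injective

Let $w$ be a word in the $\eta_n$ with $\rho(w)=1$. For large $i$, let $w_i\in F(X_i)$ be the same word in the $\eta_n^i$. It is trivial in $G_i\le G$. Hence there is an equality in $F(X_i)$ of the form
$$w_i=\prod_{l=1}^{q}f_lr_lf_l^{-1},\qquad r_l\in N_i(Y_l),\quad |Y_l|\le7,\quad |f_l|\le\ell,\tag{4}$$
for some $q$ and $\ell$.

Apply $\theta$ and take the component at $1$. Writing $\theta(f_l)=\varphi_lt_l$, we get
$$w_{i+1}=\prod_{l=1}^{q}\varphi_l(1)\cdot\theta(r_l)(t_l^{-1})\cdot\varphi_l(1)^{-1}.$$
By (∗) and Lemma 5, this is an equality of the form (4) at level $i+1$, **with the same $\ell$**. Repeating the step, we may assume that $\ell+7\le d_i$.

Perform the step once more. For each $l$, let $I_l$ be the set of coordinates of the top letters occurring in $f_l$ or $Y_l$. Then $T_{I_l}$ is a cube containing $1$. All letters of the new conjugator $\varphi_l(1)$, and all members of the new set $Y_l$, are labels on this cube. By Lemma 4, they are among the $\eta_n^{i+1}$.

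The only relations of $P_{i+1}$ whose tuples consist of these letters are laws and special relations. Both kinds hold in $D$, by §3.3. So the last equality shows that $w=1$ in $D$.

The given group embeds in $D$ by §3, and $D$ embeds in the finitely presented periodic group $G$. This proves the Theorem. ∎

### Proof of the Corollary

1. Finitely generated subgroups of finitely presented groups are recursively presented, and subgroups of periodic groups are periodic. The converse is the Theorem.

2. Apply the Theorem to $A\times\bigoplus_{m,n}B(m,n)$.

3. Choose an r.e. nonrecursive set $I=I^{-1}\subset\Lambda\setminus\{1\}$, where $\Lambda=B(2,665)$. Let $N$ be the largest nilpotent group of class at most 2 generated by involutions $a_p$, $p\in\Lambda$, subject to $[a_p,a_q]=1$ for $p^{-1}q\in I$. The group $N\rtimes\Lambda$ is finitely generated, recursively presented and periodic.

   If $1\ne q\notin I$, killing all generators of $N$ except $a_1$ and $a_q$ gives the dihedral group of order 8. So, for $q\ne1$, we have $[a_1,a_q]=1$ exactly when $q\in I$. Thus $N\rtimes\Lambda$ has unsolvable word problem. So does the finitely presented periodic group in which the Theorem embeds it. ∎

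## References

1. S. I. Adian, *The Burnside Problem and Identities in Groups*, Springer, 1979.
2. S. I. Adian, Random walks on free periodic groups, *Math. USSR-Izv.* 21 (1983).
3. G. Baumslag, E. Dyer, A. Heller, The topology of discrete groups, *J. Pure Appl. Algebra* 16 (1980).
4. M. R. Bridson, Concise presentations of direct products, arXiv:1710.05904.
5. T. Ceccherini-Silberstein, M. Coornaert, *Cellular Automata and Groups*, Springer, 2010.
6. B. Durand, A. Romashchenko, A. Shen, Fixed-point tile sets and their applications, *J. Comput. System Sci.* 78 (2012).
7. P. Gács, Reliable cellular automata with self-organization, *J. Stat. Phys.* 103 (2001).
8. R. I. Grigorchuk, On Burnside's problem on periodic groups, *Funct. Anal. Appl.* 14 (1980).
9. G. Higman, Subgroups of finitely presented groups, *Proc. Roy. Soc. London Ser. A* 262 (1961).
10. S. V. Ivanov, Weakly finitely presented infinite periodic groups, *Contemp. Math.* 296 (2002), 139–154.
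11. S. V. Ivanov, Embedding free Burnside groups in finitely presented groups, arXiv:math/0210276.
12. A. Yu. Ol'shanskii, M. V. Sapir, Non-amenable finitely presented torsion-by-cyclic groups, *Publ. Math. IHÉS* 96; arXiv:math/0208237.
13. OpenAI, *An infinite finitely presented periodic group*, manuscript, 2026 (cited from memory).
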